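\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hv}{hv}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\sep}{\mathrm{sep}}

\begin{document}


\title[Activation rates and additivity violation for the distillable key]{Activation rates and additivity violation\\ for the distillable key}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Starting from the multiplicative norm bounds of Fukuda and Nechita \cite{fn}, we show that the two-way distillable key of bipartite quantum states is neither additive nor convex. For \emph{every} entangled state $\rho$, we construct states on $O(n)$ qubits whose distillable key is at most $2^{-n}$, and which yield $n$ ebits when combined with $O(n)$ copies of $\rho$. Choosing for $\rho$ one of the recently discovered entangled states without distillable key gives a violation of additivity proportional to the number of qubits. The upper bound on the key follows from a norm estimate, valid for all tensor powers, for a data hiding scheme made of random bases and random codes. As a corollary, a state is entangled if and only if it activates entanglement distillation at a positive rate. We also obtain extensive additivity violations for the two-way private and quantum capacities of channels.
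\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper answers three questions about distillation with unlimited two-way communication. Is the distillable key additive? Which states help to distill entanglement from other states, at the level of asymptotic rates? Is the two-way private capacity of quantum channels additive? One construction settles all three. Each of the next three subsections describes one question and states our answer.

\subsection{Additivity of the distillable key}

The \emph{distillable key} $K_D(\sigma)$ of a bipartite state $\sigma$ is the rate at which Alice and Bob can extract secret bits from copies of $\sigma$ by local operations and two-way public communication, against an adversary holding a purification \cite{dw,hhho1,hhho2,cehhor}. It is at least the distillable entanglement $E_D(\sigma)$. Processing two states separately shows that $K_D$ is superadditive. Whether
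\begin{equation}\label{eq:additivity}
K_D(\sigma\otimes\rho)=K_D(\sigma)+K_D(\rho)
\end{equation}
always holds has been a long-standing open problem, as has the convexity of $K_D$; see for instance the table of entanglement measures in \cite{bcy}.

The situation is better understood for $E_D$. Every state with negative partial transpose (NPT) becomes distillable with the help of some state with positive partial transpose (PPT) \cite{evww,vw}. The recent proof by Faisal \cite{fai} that undistillable NPT states exist therefore implies that $E_D$ is not additive, as anticipated in \cite{sst}. This does not decide \eqref{eq:additivity}, because the PPT state may itself contain key \cite{hhho1}. Entangled states with $K_D=0$ are now also known \cite{oai,fai,bhptw}, but the family of such states in \cite{bhptw} is closed under tensor products, so its members do not violate \eqref{eq:additivity} among themselves.

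Our main result supplies a partner for any entangled state.

\begin{theorem}\label{thm:main}
Let $\rho$ be an entangled bipartite state. There is an integer $C=C(\rho)$ such that, for every $n\geq1$, some bipartite state $\sigma_n$ of total dimension at most $2^{Cn}$ satisfies
\begin{equation}
K_D(\sigma_n)\leq 2^{-n}\qquad\text{and}\qquad E_D\big(\sigma_n\otimes\rho^{\otimes Cn}\big)\geq n.
\end{equation}
\end{theorem}

If $K_D(\rho)=0$, then for the pair $\sigma_n$, $\rho^{\otimes Cn}$ the left side of \eqref{eq:additivity} is at least $n$, while the right side is at most $2^{-n}$. A gap linear in the number of qubits is the largest possible, up to the constant. Convexity fails by a comparable amount, see Corollary \ref{cor:states}.

\subsection{Activation rates of entangled states}

Activation of bound entanglement was discovered in \cite{hhh}. Masanes \cite{mas} proved that every entangled state improves the teleportation fidelity that can be reached, with postselection, from one copy of some other state; see \cite{bra} for a quantitative version. These results give no control of asymptotic rates. To measure the effect on rates, we define the \emph{activation rate} of $\rho$ by
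\begin{equation}\label{eq:activation}
\alpha(\rho)=\inf_{\varepsilon>0}\ \sup\big\{E_D(\sigma\otimes\rho)\, :\, K_D(\sigma)\leq\varepsilon\big\}.
\end{equation}
It counts the ebits that a copy of $\rho$ releases from states which, alone, are almost useless even for cryptography. It is a relative of the potential capacities of \cite{wy}.

\begin{theorem}\label{thm:activation}
A bipartite state $\rho$ is entangled if and only if $\alpha(\rho)>0$.
\end{theorem}

\subsection{Two-way capacities and additivity violation}

The unassisted quantum and private capacities of channels are not additive \cite{sy,lwzg,ss}. The examples in these works involve erasure channels, which become useful on their own once two-way communication is allowed. Let $Q_\leftrightarrow\leq P_\leftrightarrow$ denote the quantum and private capacities assisted by two-way public communication.

\begin{theorem}\label{thm:channels}
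For every $n\geq1$ there are channels $\mathcal L_n$ and $\mathcal N_n$, with $O(n)$ input and output qubits, such that
\begin{equation}
P_\leftrightarrow(\mathcal L_n)\leq2^{-n},\qquad P_\leftrightarrow(\mathcal N_n)=0,\qquad Q_\leftrightarrow(\mathcal L_n\otimes\mathcal N_n)\geq n.
\end{equation}
\end{theorem}

\subsection{Structure of the paper}

Sections \ref{sec:prelim} and \ref{sec:bound} contain general tools, and Sections \ref{sec:cell}--\ref{sec:violation} contain the construction and its consequences.

Section \ref{sec:prelim} fixes the notation and records the linearization argument that we take from \cite{fn}. In Section \ref{sec:bound} we bound $K_D$ by a norm of tensor powers. In Section \ref{sec:cell} we build from $\rho$ a separable state, called a \emph{cell}, which stores one symbol. The symbol can be read much more often with the help of $\rho$ than without it. Section \ref{sec:tensor} contains the main estimate, which controls joint measurements on any number of cells. In Section \ref{sec:code} we hide the label of a Bell state in a row of cells and prove Theorem \ref{thm:main}. Section \ref{sec:violation} derives the other theorems and compares the method with earlier ones.

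\section{Preliminaries}\label{sec:prelim}

All spaces are finite dimensional, logarithms are in base $2$, and $h_2$ is the binary entropy. We write $\|\cdot\|$ for the operator norm. On a space of dimension $\Delta$, the normalized trace is $\tr=\Delta^{-1}\Tr$. A \emph{density} is an operator $X\geq0$ with $\tr X=1$. The density of a state $\sigma$ is $\hat\sigma=\Delta\sigma$, so the maximally mixed state has density $I$.

\subsection{Separable operators and distillation}

The words \emph{product} and \emph{separable} always refer to the cut between Alice and Bob. In particular, a product vector may be entangled among the systems of one party. An operator is separable if it is a nonnegative combination of projections onto product vectors. The identity is an interior point of the cone of separable operators \cite{gb}. For Hermitian $X,Y$, we write
\begin{equation}
X\preceq Y\quad\iff\quad\langle z,Xz\rangle\leq\langle z,Yz\rangle\ \text{ for all product vectors } z,
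\end{equation}
and we let $h_\sep(X)$ be the least $h$ with $X\preceq hI$. The following fact is standard, compare \cite{hm}.

\begin{lemma}\label{lem:order}
If $X\preceq Y$ and $S$ is separable, then $X\otimes S\preceq Y\otimes S$. In particular, $h_\sep(S^{\otimes\ell})\leq h_\sep(S)^\ell$.
\end{lemma}
\begin{proof}
By linearity we may assume that $S$ projects onto a product vector. Contracting a product vector of the joint system with this vector leaves a product vector, which proves the first claim. For the second, replace the factors $S$ by $h_\sep(S)I$ one at a time.
\end{proof}

A \emph{key protocol} for $\sigma^{\otimes n}$ consists of finitely many rounds of local instruments and public messages. It produces a transcript $\pi$ and keys $s_A,s_B\in\{1,\dots,M\}$. The adversary holds $\pi$ and a purification of the input. The error is the trace distance to a state in which the keys are equal, uniform and independent of the adversary. Then $K_D(\sigma)$ is the supremum of $\limsup_n n^{-1}\log M$ over sequences of protocols with vanishing error \cite{cehhor}. The quantity $E_D$ is defined in the same way, with local operations and classical communication (LOCC) and maximally entangled targets.

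Both quantities are monotone under LOCC and are multiplied by $j$ when $\sigma$ is replaced by $\sigma^{\otimes j}$, and $E_D\leq K_D$ \cite{hhho2}. We also use the hashing inequality of \cite{dw}: $E_D(\sigma_{AB})\geq H(\sigma_B)-H(\sigma_{AB})$, where $H$ is the von Neumann entropy.

The next result is not used in the proofs of Theorems \ref{thm:main} and \ref{thm:activation}. It is due to OpenAI \cite{oai}; for NPT examples, see \cite[Proposition 6]{fai} and \cite{bhptw}.

\begin{theorem}[\cite{oai}]\label{thm:zero}
There is an entangled bipartite state $\rho$ with $K_D(\rho)=0$.
\end{theorem}

\subsection{Weyl operators and linearization}

Index a basis of $\C^\Delta$, where $\Delta=a^d$, by $\mathbb Z_a^d$, and put $\omega=e^{2\pi i/a}$. The Weyl operators are the $\Delta^2$ unitaries $W_{(u,v)}|y\rangle=\omega^{v\cdot y}|y+u\rangle$, with $(u,v)\in\mathbb Z_a^{2d}$. Let $F$ be the flip and $\Phi$ the standard maximally entangled state on $\C^\Delta\otimes\C^\Delta$. Then
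\begin{equation}\label{eq:weyl}
\begin{gathered}
\sum_mW_mXW_m^*=\Delta\Tr(X)\,I,\\
\sum_mW_m\otimes W_m^*=\Delta F,\qquad\sum_mW_m\otimes\overline{W_m}=\Delta^2\Phi.
\end{gathered}
\end{equation}
The \emph{Bell states} $\Phi_m=(I\otimes W_m)\Phi(I\otimes W_m)^*$ are orthogonal and sum to $I$.

Suppose that $a=q$ is an odd prime. Then $W_m^q=I$, and $W_m^\xi$ equals $W_{\xi m}$ up to a phase for $\xi\in\F_q$. In particular, $W_m^\xi$ is traceless if $\xi m\neq0$. For $\xi\neq0$, \eqref{eq:weyl} gives
\begin{equation}\label{eq:flip}
\frac1{\Delta^2-1}\Big\|\sum_{m\neq0}W_m^\xi\otimes(W_m^\xi)^*\Big\|=\frac{\|\Delta F-I\|}{\Delta^2-1}=\frac1{\Delta-1}\leq\frac2\Delta.
\end{equation}

In \cite[Section 4]{fn}, following the lead of Montanaro \cite{mon}, a quadratic quantity is linearized with the flip and then bounded by an operator norm. This norm is multiplicative, so one computation controls all tensor powers, however entangled the input is. We need the argument in the following form.

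\begin{lemma}\label{lem:linear}
Let $(X_\lambda)$ be a finite family of operators, let $w(\lambda)\geq0$, and let $\Pi$ be a projection. Then
\begin{equation}
\sum_\lambda w(\lambda)\,\|\Pi X_\lambda\Pi\|^2\leq(\Tr\Pi)^2\,\Big\|\sum_\lambda w(\lambda)\,X_\lambda\otimes X_\lambda^*\Big\|.
\end{equation}
The norm on the right is multiplicative under tensor products of families with product weights.
\end{lemma}
\begin{proof}
We have
\[
\|\Pi X\Pi\|^2\leq\Tr(\Pi X\Pi X^*)=\Tr\big[(\Pi\otimes\Pi)F(\Pi\otimes\Pi)\,(X\otimes X^*)\big],
\]
and $(\Pi\otimes\Pi)F(\Pi\otimes\Pi)$ has trace norm $(\Tr\Pi)^2$. Summing over $\lambda$ gives the inequality. For a product family, the operator on the right is a tensor product.
\end{proof}

\subsection{Random bases}

We need bases in which no vector is concentrated more than a few times. Such uncertainty relations for random bases are well known from information locking \cite{dhlst,hlsw,fhs}. We prove the version that we use.

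\begin{lemma}\label{lem:bases}
For every integer $\kappa\geq2$ there are $\gamma\in(0,1/4)$ and $L_0$ with the following property. For $L\geq L_0$, the space $\C^L$ has $\kappa$ orthonormal bases, with rank one projections $(P^k_m)_m$ for $k=1,\dots,\kappa$, such that
\begin{equation}\label{eq:uncertainty}
\sum_{k=1}^\kappa\sum_{m\in H_k}P^k_m\leq2I\qquad\text{whenever } |H_1|,\dots,|H_\kappa|\leq2\gamma L.
\end{equation}
\end{lemma}
\begin{proof}
Take the columns of independent Haar unitaries $U_1,\dots,U_\kappa$, and let $j=\lceil2\gamma L\rceil$. For $k\neq k'$ the matrix $V=U_k^*U_{k'}$ is Haar distributed. Hence, for fixed unit vectors $u,v$, the event $|\langle u,Vv\rangle|>1/(2\kappa)$ has probability at most $e^{-(L-1)/(4\kappa^2)}$.

The unit sphere of $\C^j$ has a $1/4$-net of size at most $9^{2j}$, and the norm of a $j\times j$ matrix is at most twice the largest modulus of its matrix elements between points of the net. So all $j\times j$ submatrices of all these matrices $V$ have norm at most $1/\kappa$, except with probability at most
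\[
\kappa^2\binom Lj^2\,9^{4j}\,e^{-(L-1)/(4\kappa^2)}.
\]
If $\gamma$ is small enough, this tends to $0$ as $L\to\infty$.

On the good event, the projections $P_k=\sum_{m\in H_k}P^k_m$ satisfy $\|P_kP_{k'}\|\leq1/\kappa$ for $k\ne k'$. The operator $\sum_kP_k$ has the same norm as the block matrix $(P_kP_{k'})_{k,k'}$, and this norm is at most $1+(\kappa-1)/\kappa$.
\end{proof}

\section{A bound on the distillable key via tensor powers}\label{sec:bound}

\subsection{The separable norm}

The following is a variant of the distinguishability norms of \cite{mww}.

\begin{definition}
For an operator $X$ on a bipartite space, let
\begin{equation}
\|X\|_\sep=\sup\big\{|\tr(TX)|\, :\, T\text{ is separable and } T\leq I\big\}.
\end{equation}
\end{definition}

\begin{lemma}\label{lem:unitaries}
If $U$ and $V$ are unitaries on additional systems of Alice and Bob respectively, then $\|U\otimes V\otimes X\|_\sep\leq\|X\|_\sep$.
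\end{lemma}
\begin{proof}
Choose eigenbases of $U$ and $V$, with eigenvalues $u_i$ and $v_j$. Let $T\leq I$ be separable, and let $T_{ij}$ be its diagonal blocks in the product of these bases. Each $T_{ij}$ is separable and at most $I$. The number $\tr[T(U\otimes V\otimes X)]$ is the average of the numbers $u_iv_j\tr(T_{ij}X)$.
\end{proof}

\subsection{From norm bounds to rate bounds}

\begin{proposition}\label{prop:key}
Let $\sigma$ be a bipartite state of total dimension $\Delta$, and let $0<\delta\leq1/12$. Suppose that
\begin{equation}\label{eq:powers}
\big\|(\hat\sigma-I)^{\otimes j}\big\|_\sep\leq\delta^j\qquad\text{for all } j\geq1.
\end{equation}
Then $K_D(\sigma)\leq h_2(6\delta)+6\delta\log\Delta$.
\end{proposition}
\begin{proof}
Call the claimed bound $\beta$, and put $X=\hat\sigma-I$, so that $\|X\|\leq\Delta$. We have $\hat\sigma^{\otimes n}=\sum_JX_J$, where $J$ runs over the subsets of $\{1,\dots,n\}$ and $X_J$ acts as $X$ on the copies in $J$ and as $I$ on the others. Let $T\leq I$ be separable.

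For $|J|\leq6\delta n$ we use $|\tr(TX_J)|\leq\Delta^{6\delta n}\tr T$. There are at most $2^{nh_2(6\delta)}$ such sets. By Lemma \ref{lem:unitaries} and \eqref{eq:powers}, the sets of a given size $j>6\delta n$ contribute at most
\[
\binom nj\delta^j\leq(en\delta/j)^j\leq2^{-j}.
\]
Therefore
\begin{equation}\label{eq:test}
\Tr(T\sigma^{\otimes n})\leq2^{n\beta}\tr T+2^{1-6\delta n}.
\end{equation}

We now apply the conditional independence test of Tyagi and Watanabe \cite{tw}. Consider a key protocol with key size $M$ and error $\varepsilon$. The measurement operator of an outcome $(\pi,s_A,s_B)$ has the form $A_{\pi,s_A}\otimes B_{\pi,s_B}$, with positive factors. Let $\mathbb Q$ be the distribution of the outcome when the input is maximally mixed. Under $\mathbb Q$, the two keys are independent given $\pi$. Consider the event
\[
s_A=s_B\qquad\text{and}\qquad\mathbb Q(s_B\mid\pi)\leq2/M.
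\]
Its operator $T$ is separable and at most $I$. By conditional independence, $\tr T\leq2/M$. For each $\pi$, fewer than $M/2$ values of $s_B$ violate the second condition. So the event has probability at least $1/2$ for an ideal key, and $\Tr(T\sigma^{\otimes n})\geq1/2-\varepsilon$. Now \eqref{eq:test} gives
\[
\tfrac12-\varepsilon-2^{1-6\delta n}\leq2^{n\beta+1}/M.
\]
Letting $n\to\infty$ and $\varepsilon\to0$ proves the claim.
\end{proof}

\section{A separable cell adapted to an entangled state}\label{sec:cell}

From now until the end of Section \ref{sec:code}, $\rho$ is a fixed entangled state. By enlarging one local space, we assume that its two local dimensions are equal.

A cell stores a symbol $x$ in three stages. The symbol is encoded as an eigenvalue of a Weyl operator $W_m$ on Bob's side. The index $m$ is written in the $k$-th random basis on Alice's side. Finally, $k$ is encoded in a shared separable state, from which it is easier to guess when $\rho$ is available.

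\subsection{Parameters and definition}

The full transpose $\rho^\top$ is entangled, so there is a Hermitian operator $E\succeq0$ with $\Tr(\rho^\top E)<0$. For small $\eta>0$ the operator $S_0=I-\eta E$ is separable, and $h_\sep(S_0)\leq1<\Tr(\rho^\top S_0)$. Choose $\ell$ with $\Tr(\rho^\top S_0)^\ell\geq384$. Let $S$ be the density proportional to $S_0^{\otimes\ell}$, acting on $A'B'=\C^b\otimes\C^b$. It is separable, and Lemma \ref{lem:order} gives
\begin{equation}\label{eq:gap}
\Tr\big[(\rho^{\otimes\ell})^\top S\big]\geq384\,h_\sep(S).
\end{equation}
Put $\kappa=b^4$. Let $k=1,\dots,\kappa$ enumerate the pairs $(U,V)$ of Weyl operators on $\C^b$, and define $S_k=(U\otimes V)S(U\otimes V)^*$. Each $S_k$ is a separable density with $h_\sep(S_k)=h_\sep(S)$, and $\kappa^{-1}\sum_kS_k=I$ by \eqref{eq:weyl}.

We choose the remaining parameters in the following order. They depend on $\rho$ only.
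\begin{itemize}
\item Put $p=h_\sep(S)/\kappa>0$ and $\theta=24p$.
\item Let $q$ be an odd prime with $q^\theta\geq4$, and put $\omega=e^{2\pi i/q}$.
\item Let $\gamma$ and $L_0$ be given by Lemma \ref{lem:bases} for $\kappa$.
\item Let $D=q^d$ be so large that $L:=D^2-1\geq L_0$ and
\begin{equation}\label{eq:D}
qb\sqrt{2/D}\leq p\gamma,\qquad qb\sqrt{2\kappa/\gamma}\;D^{-\theta/4}\leq\tfrac12.
\end{equation}
\end{itemize}

Below, $m$ runs over the $L$ nonzero elements of $\F_q^{2d}$. Alice has a further system $A''=\C^L$, carrying the projections $P^k_m$ of Lemma \ref{lem:bases}. Bob has a further system $B''=\C^D$, on which we define, for $x\in\F_q$,
\begin{equation}\label{eq:G}
G_{m,x}=\sum_{\xi\in\F_q}\omega^{-\xi x}\,W_m^\xi.
\end{equation}
This is $q$ times the spectral projection of $W_m$ for the eigenvalue $\omega^x$, and it is a density.

\begin{definition}
The \emph{cell} storing $x\in\F_q$ is the state on $A''A':B'B''$ with density
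\begin{equation}
\Gamma_x=\tfrac12I+\tfrac12\Omega_x,\qquad\text{where}\qquad\Omega_x=\frac1\kappa\sum_{k,m}P^k_m\otimes S_k\otimes G_{m,x}.
\end{equation}
\end{definition}

Both $\Omega_x$ and $\Gamma_x$ are separable densities. The state with density $\Omega_x$ is prepared by drawing $(k,m)$ uniformly and preparing the three factors independently.

It is convenient to attach a \emph{label} $\lambda$ to each term of $\Gamma_x$. A label is either a pair $(k,m)$ or the symbol $\perp$, which stands for the noise term. Put
\begin{equation}
R_\perp=\tfrac12I,\quad R_{(k,m)}=\frac1{2\kappa}P^k_m\otimes S_k,\qquad G_{\perp,x}=I,\quad G_{(k,m),x}=G_{m,x}.
\end{equation}
The operators $R_\lambda$ act on $A''A'B'$ and are separable, and
\begin{equation}\label{eq:labels}
\sum_\lambda R_\lambda=I,\qquad\Gamma_x=\sum_\lambda R_\lambda\otimes G_{\lambda,x},\qquad\frac1q\sum_x\Gamma_x=I.
\end{equation}

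\subsection{Reading a cell with assistance}

\begin{proposition}\label{prop:read}
There is an LOCC protocol, acting on one cell and $\ell$ copies of $\rho$, in which Bob outputs the stored symbol $x$ with probability at least $8\theta$, whatever $x$ is. Moreover, $\theta\leq1/16$.
\end{proposition}
\begin{proof}
Alice measures $A'$ and her half of $\rho^{\otimes\ell}$ with the projections $(U\otimes I)\Phi(U\otimes I)^*$, where $U$ runs over the Weyl operators on $A'$. Bob does the same on his side, and they exchange their outcomes. The joint outcome $k'=(U,V)$ has the measurement operator
\[
b^{-2}\,(U\otimes V)(\rho^{\otimes\ell})^\top(U\otimes V)^*
\]
on $A'B'$. If $A'B'$ is in the state $S_k/b^2$, then by \eqref{eq:gap} the event $k'=k$ has probability
\[
\kappa^{-1}\Tr\big[(\rho^{\otimes\ell})^\top S\big]\geq384p=16\theta.
\]
In particular, $16\theta\leq1$.

Alice now measures $A''$ in the basis $k'$ and announces her outcome $m'$. Bob measures $W_{m'}$ on $B''$, and outputs $y$ if he finds the eigenvalue $\omega^y$. With probability $1/2$ the label of the cell is a pair $(k,m)$. If in addition $k'=k$, then $m'=m$ and $y=x$.
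\end{proof}

\subsection{An inequality for a single cell}

The next inequality expresses that, without assistance, Alice and Bob can rarely confine the label to a short list. Define
\begin{equation}\label{eq:Z}
Z_x=\Omega_x+\tfrac32p\,I.
\end{equation}
This operator is separable, and $\tr Z_x=1+\frac32p\leq2^{3p}=2^{\theta/8}$.

\begin{proposition}\label{prop:single}
Let $H$ be a set of at most $\gamma L$ pairs $(k,m)$. For every $x\in\F_q$,
\begin{equation}
\Gamma_x+\sum_{\lambda\in H}R_\lambda\otimes G_{\lambda,x}\ \preceq\ Z_x.
\end{equation}
\end{proposition}
\begin{proof}
The left side equals $\frac12I+\Omega_x-\sum_{(k,m)\notin H}R_{(k,m)}\otimes G_{m,x}$. So we must show that
\begin{equation}\label{eq:light}
\frac1\kappa\sum_{(k,m)\notin H}\big\langle z,(P^k_m\otimes S_k\otimes G_{m,x})z\big\rangle\geq1-3p
\end{equation}
for $z=z_A\otimes z_B$, with unit vectors $z_A\in A''A'$ and $z_B\in B'B''$.

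Let $\Pi$ be the support projection of the marginal of $z_B$ on $B''$. Its rank is at most $b$, and $(I\otimes\Pi)z=z$. By Lemma \ref{lem:linear}, \eqref{eq:flip} and the Cauchy--Schwarz inequality, the average of $\|\Pi W_m^\xi\Pi\|$ over $m$ is at most $b\sqrt{2/D}$ for each $\xi\neq0$. By \eqref{eq:G} and \eqref{eq:D}, the average of $\|\Pi(G_{m,x}-I)\Pi\|$ is then at most $p\gamma$. Markov's inequality shows that
\[
\Pi G_{m,x}\Pi\geq(1-p)\Pi
\]
for all $m$ outside a set $H'$ of size at most $\gamma L$.

Let $H_k=H'\cup\{m:(k,m)\in H\}$, so that $|H_k|\leq2\gamma L$, and let $P_k=\sum_{m\in H_k}P^k_m$. All terms in \eqref{eq:light} are nonnegative. Keeping only those with $m\notin H_k$, we bound the left side of \eqref{eq:light} from below by
\[
\frac{1-p}\kappa\sum_k\big\langle z,((I-P_k)\otimes S_k\otimes I)z\big\rangle=(1-p)\Big(1-\frac1\kappa\sum_k\big\langle z,(P_k\otimes S_k\otimes I)z\big\rangle\Big).
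\]
By Lemma \ref{lem:order}, $P_k\otimes S_k\otimes I\preceq h_\sep(S)\,P_k\otimes I\otimes I$. By \eqref{eq:uncertainty}, $\sum_kP_k\leq2I$. The last expression is therefore at least $(1-p)(1-2p)\geq1-3p$.
\end{proof}

\begin{remark}
The noise term $\frac12I$ in $\Gamma_x$ makes the majorant $Z_x$ separable. This is what allows us to take tensor products in Proposition \ref{prop:single}, since the order $\preceq$ is not stable under general tensor products.
\end{remark}

\section{Multiplicative bounds for many cells}\label{sec:tensor}

Consider $\nu$ cells. For $x\in\F_q^\nu$ and a string of labels $\lambda=(\lambda_1,\dots,\lambda_\nu)$, the symbols $\Gamma_x$, $Z_x$, $R_\lambda$ and $G_{\lambda,x}$ now denote tensor products over the cells. We write $\lambda_{<i}=(\lambda_1,\dots,\lambda_{i-1})$.

\subsection{Adaptive lists}

\begin{lemma}\label{lem:lists}
For each $i$ and each $\lambda_{<i}$, let $H_i(\lambda_{<i})$ be a set of at most $\gamma L$ pairs $(k,m)$. Let $\hv(\lambda)$ be the number of positions $i$ with $\lambda_i\in H_i(\lambda_{<i})$. Then, for all $x\in\F_q^\nu$,
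\begin{equation}
\sum_\lambda2^{\hv(\lambda)}\,R_\lambda\otimes G_{\lambda,x}\ \preceq\ Z_x.
\end{equation}
\end{lemma}
\begin{proof}
We use induction on $\nu$, the case $\nu=1$ being Proposition \ref{prop:single}. Fix $\lambda_{<\nu}$ and sum over $\lambda_\nu$. The operator on the first $\nu-1$ cells is separable. By Proposition \ref{prop:single} and Lemma \ref{lem:order}, we may thus replace the sum on the last cell by $Z_{x_\nu}$. This operator is separable and independent of $\lambda_{<\nu}$. The induction hypothesis and Lemma \ref{lem:order} finish the proof.
\end{proof}

\subsection{The main estimate}

For $f:\F_q^\nu\to\mathbb R$, put $\|f\|_1=\sum_x|f(x)|$ and $\hat f(\xi)=\sum_xf(x)\,\omega^{-\xi\cdot x}$. Let $|\xi|$ be the number of nonzero coordinates of $\xi\in\F_q^\nu$.

\begin{theorem}\label{thm:fourier}
Let $\nu\geq1$, and suppose that $\hat f(\xi)=0$ whenever $|\xi|<\theta\nu$. Then
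\begin{equation}
\Big\|\sum_{x\in\F_q^\nu}f(x)\,\Gamma_x\Big\|_\sep\leq2\cdot2^{-\theta\nu/8}\,\|f\|_1.
\end{equation}
\end{theorem}
\begin{proof}
Let $X=\sum_xf(x)\Gamma_x$, and fix a unit product vector $z$ on the $\nu$ cells. By \eqref{eq:labels},
\[
\mu(\lambda)=\langle z,(R_\lambda\otimes I)z\rangle
\]
is a probability distribution on strings of labels. Let $H_i(\lambda_{<i})$ consist of the pairs $(k,m)$ whose conditional probability under $\mu$ at position $i$, given $\lambda_{<i}$, exceeds $1/(\gamma L)$. If $\lambda_{<i}$ has probability zero, take this set to be empty. These sets have at most $\gamma L$ elements. Define $\hv$ from them as in Lemma \ref{lem:lists}, and call $\lambda$ \emph{heavy} if $\hv(\lambda)>\theta\nu/4$ and \emph{light} otherwise. We split
\begin{equation}
\langle z,Xz\rangle=\sum_\lambda\sum_xf(x)\,\langle z,(R_\lambda\otimes G_{\lambda,x})z\rangle=\Sigma_{\mathrm{heavy}}+\Sigma_{\mathrm{light}}
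\end{equation}
according to the type of $\lambda$.

\smallskip
\emph{Heavy strings.} The operators $R_\lambda\otimes G_{\lambda,x}$ are positive, and $2^{\hv(\lambda)-\theta\nu/4}\geq1$ for heavy $\lambda$. Lemma \ref{lem:lists} therefore gives
\begin{equation}\label{eq:heavy}
|\Sigma_{\mathrm{heavy}}|\leq2^{-\theta\nu/4}\sum_x|f(x)|\,\langle z,Z_xz\rangle.
\end{equation}

\smallskip
\emph{Light strings.} On one cell, put $V_{(k,m),\xi}=W_m^\xi$, and let $V_{\perp,\xi}$ be $I$ for $\xi=0$ and $0$ otherwise. Extend this notation to strings by tensor products. By \eqref{eq:G}, $G_{\lambda,x}=\sum_\xi\omega^{-\xi\cdot x}V_{\lambda,\xi}$, so
\[
\Sigma_{\mathrm{light}}=\sum_{|\xi|\geq\theta\nu}\hat f(\xi)\sum_{\lambda\text{ light}}\langle z,(R_\lambda\otimes V_{\lambda,\xi})z\rangle.
\]
Let $\Pi$ be the support projection of the marginal of $z$ on $(B'')^{\otimes\nu}$. As $z$ is a product vector, this marginal is purified by $(B')^{\otimes\nu}$, so $\Tr\Pi\leq b^\nu$. Since $(I\otimes\Pi)z=z$ and $R_\lambda\geq0$,
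\[
|\langle z,(R_\lambda\otimes V_{\lambda,\xi})z\rangle|\leq\mu(\lambda)\,\|\Pi V_{\lambda,\xi}\Pi\|.
\]
Using $|\hat f(\xi)|\leq\|f\|_1$ and the Cauchy--Schwarz inequality, we get
\begin{equation}\label{eq:CS}
|\Sigma_{\mathrm{light}}|\leq\|f\|_1\sum_{|\xi|\geq\theta\nu}\Big(\sum_{\lambda\text{ light}}\mu(\lambda)\,\|\Pi V_{\lambda,\xi}\Pi\|^2\Big)^{1/2}.
\end{equation}

We now dominate $\mu$ by a product weight. Put $w(\perp)=1$, $w(k,m)=1/(\gamma L)$ and $w(\lambda)=\prod_iw(\lambda_i)$. If $\lambda_i\notin H_i(\lambda_{<i})$, the conditional probability of $\lambda_i$ is at most $w(\lambda_i)$. Otherwise it is at most $1\leq D^2w(\lambda_i)$. By the chain rule,
\begin{equation}\label{eq:dominate}
\mu(\lambda)\leq D^{\theta\nu/2}\,w(\lambda)\qquad\text{for light }\lambda.
\end{equation}

On one cell, the norm of $\sum_\lambda w(\lambda)V_{\lambda,\xi}\otimes V_{\lambda,\xi}^*$ equals $1+\kappa/\gamma\leq2\kappa/\gamma$ for $\xi=0$. For $\xi\neq0$ it is at most $2\kappa/(\gamma D)$, by \eqref{eq:flip}. Lemma \ref{lem:linear}, with its multiplicativity, gives on $\nu$ cells
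\begin{equation}\label{eq:mult}
\sum_\lambda w(\lambda)\,\|\Pi V_{\lambda,\xi}\Pi\|^2\leq b^{2\nu}\,(2\kappa/\gamma)^\nu\,D^{-|\xi|}.
\end{equation}
There are at most $q^\nu$ values of $\xi$. Inserting \eqref{eq:dominate} and \eqref{eq:mult} into \eqref{eq:CS} and using \eqref{eq:D}, we obtain
\begin{equation}\label{eq:lightsum}
|\Sigma_{\mathrm{light}}|\leq\|f\|_1\Big(qb\sqrt{2\kappa/\gamma}\;D^{-\theta/4}\Big)^\nu\leq2^{-\nu}\|f\|_1.
\end{equation}

\smallskip
\emph{Conclusion.} By \eqref{eq:heavy} and \eqref{eq:lightsum}, $|\langle z,Xz\rangle|\leq\langle z,Yz\rangle$, where
\[
Y=2^{-\theta\nu/4}\sum_x|f(x)|\,Z_x+2^{-\nu}\|f\|_1\,I.
\]
The positive operator $Y$ does not depend on $z$. A separable $T\leq I$ is a nonnegative combination of projections onto product vectors, so
\[
|\tr(TX)|\leq\tr(TY)\leq\tr Y\leq\big(2^{-\theta\nu/4}\,2^{\theta\nu/8}+2^{-\nu}\big)\|f\|_1.
\]
This is at most $2\cdot2^{-\theta\nu/8}\|f\|_1$.
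\end{proof}

\section{Random codes and hidden Bell states}\label{sec:code}

\subsection{The code}

We spread a secret over $N$ cells by coset coding, as in \cite{ow}. Put
\begin{equation}
s=\Big\lfloor\frac{\theta N}{32\log q}\Big\rfloor,\qquad t=\lceil2\theta N\rceil,\qquad r=q^s.
\end{equation}
We assume that $N$ is so large that $s\geq1$. Then $2s+t\leq3\theta N$ and $r^2\leq2^{\theta N/16}$. A secret $e\in\F_q^{2s}$ is encoded, with a uniformly random $v\in\F_q^t$, as the word
\begin{equation}
x(e,v)=e\mathsf M_1+v\mathsf M_2+g\in\F_q^N.
\end{equation}
Here $\mathsf M_1$ and $\mathsf M_2$ are matrices over $\F_q$ of sizes $2s\times N$ and $t\times N$, and $g\in\F_q^N$.

\begin{lemma}\label{lem:code}
One can choose $\mathsf M_1,\mathsf M_2,g$ with the following properties.
\begin{enumerate}[i)]
\item Every nonzero $\xi\in\F_q^N$ with $\mathsf M_2\xi=0$ satisfies $|\xi|>\theta N$.
\item Let $(e,v)$ be uniform, store $x(e,v)$ in $N$ cells, and read each cell as in Proposition \ref{prop:read}. Then Bob can recover $e$ with error probability at most $4\cdot2^{-\theta N}$.
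\end{enumerate}
\end{lemma}
\begin{proof}
Choose all entries independently and uniformly. At most $2^Nq^{\theta N}$ vectors $\xi$ have $|\xi|\leq\theta N$. So i) fails with probability at most
\[
2^Nq^{\theta N-t}\leq(2q^{-\theta})^N\leq2^{-N}.
\]

Let $y$ be the word that Bob reads. He looks for a unique pair $(e',v')$ whose codeword agrees with $y$ in at least $4\theta N$ positions. Given the stored word, the positions are read independently, each correctly with probability at least $8\theta$. By the Chernoff bound, the true pair fails the test with probability at most $\exp(-\theta N)$.

The codewords of distinct pairs are uniform and pairwise independent, so the codeword of any other pair is uniform and independent of $y$. It passes the test with probability at most $2^Nq^{-4\theta N}$. There are at most $q^{3\theta N}$ pairs. The expected error probability is thus at most $\exp(-\theta N)+2^{-N}\leq2\cdot2^{-\theta N}$, and ii) fails with probability at most $1/2$. Hence some choice satisfies both i) and ii).
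\end{proof}

\subsection{A data hiding scheme}

Fix such a code, and define separable densities on $N$ cells by
\begin{equation}
\tau_e=q^{-t}\sum_{v\in\F_q^t}\Gamma_{x(e,v)},\qquad e\in\F_q^{2s}.
\end{equation}
With $\ell N$ copies of $\rho$, the secret $e$ can be read from $\tau_e$. Without them it is hidden, and the bound expressing this is multiplicative.

\begin{proposition}\label{prop:hiding}
For all $j\geq1$ and all $e_1,\dots,e_j\in\F_q^{2s}$,
\begin{equation}
\big\|(\tau_{e_1}-I)\otimes\cdots\otimes(\tau_{e_j}-I)\big\|_\sep\leq\big(4\cdot2^{-\theta N/8}\big)^j.
\end{equation}
\end{proposition}
\begin{proof}
Let $f_e$ be the distribution of $x(e,v)$, for uniform $v$, minus the uniform distribution on $\F_q^N$. Then $\|f_e\|_1\leq2$, and $\tau_e-I=\sum_xf_e(x)\Gamma_x$ by \eqref{eq:labels}. The coefficient $\hat f_e(\xi)$ vanishes if $\xi=0$ or $\mathsf M_2\xi\neq0$. By Lemma \ref{lem:code} i), it vanishes whenever $|\xi|\leq\theta N$. So $f=f_{e_1}\otimes\cdots\otimes f_{e_j}$ satisfies the hypothesis of Theorem \ref{thm:fourier} with $\nu=jN$, and $\|f\|_1\leq2^j$.
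\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $(\Phi_e)_{e\in\F_q^{2s}}$ be the Bell states of $\C^r\otimes\C^r$, shared by Alice and Bob. Let $\sigma$ be the state with density
\begin{equation}
\hat\sigma=\sum_e\Phi_e\otimes\tau_e.
\end{equation}
It is a uniformly random Bell state together with the encoding of its label. Its total dimension is $\Delta=r^2(Lb^2D)^N$, so $\log\Delta\leq C_1N$, with $C_1$ depending only on $\rho$.

First, we bound the key. Since $\sum_e\Phi_e=I$,
\[
\hat\sigma-I=r^{-2}\sum_e(r^2\Phi_e)\otimes(\tau_e-I),
\]
which is an average over the $r^2$ values of $e$. By \eqref{eq:weyl}, each $r^2\Phi_e$ is a sum of $r^2$ operators $U\otimes V$ with $U,V$ unitary. Expanding the tensor power and using Lemma \ref{lem:unitaries} and Proposition \ref{prop:hiding}, we find
\[
\big\|(\hat\sigma-I)^{\otimes j}\big\|_\sep\leq\big(4r^2\,2^{-\theta N/8}\big)^j\leq\delta^j,\qquad\text{where }\delta=4\cdot2^{-\theta N/16}.
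\]
For all large $N$, Proposition \ref{prop:key} gives
\begin{equation}\label{eq:upper}
K_D(\sigma)\leq h_2(6\delta)+6\delta\,C_1N\leq2^{-\theta N/32}.
\end{equation}

Next, suppose that Alice and Bob also share $\rho^{\otimes\ell N}$. Bob obtains an estimate $e'$ of $e$ as in Lemma \ref{lem:code} ii), and applies $W_{e'}^*$ to his half of the Bell state. Everything else is discarded. The result is a mixture of Bell states in which $\Phi$ has weight $1-\varepsilon$, with $\varepsilon\leq4\cdot2^{-\theta N}$. Its entropy is at most $h_2(\varepsilon)+2\varepsilon\log r$, and Bob's marginal is maximally mixed. Since $\log r\geq\theta N/32-\log q$, the hashing inequality gives, for all large $N$,
\begin{equation}\label{eq:lower}
E_D\big(\sigma\otimes\rho^{\otimes\ell N}\big)\geq(1-2\varepsilon)\log r-1\geq\theta N/64.
\end{equation}

Finally, choose an integer $C_0\geq64/\theta$ such that \eqref{eq:upper} and \eqref{eq:lower} hold for all $N\geq C_0$. Let $\sigma_n$ be the state $\sigma$ for $N=C_0n$. Any integer $C\geq C_0\max(\ell,C_1)$ has the required properties, since surplus copies of $\rho$ can be discarded.
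\end{proof}

\section{Additivity violations}\label{sec:violation}

\subsection{States}

\begin{corollary}\label{cor:states}
For every $n\geq1$ there are bipartite states $\sigma$ and $\sigma'$, on a common space of $O(n)$ qubits, such that $K_D(\sigma)\leq2^{-n}$, $K_D(\sigma')=0$, and
\begin{equation}
E_D(\sigma\otimes\sigma')\geq n,\qquad E_D\big(\tfrac12\sigma+\tfrac12\sigma'\big)\geq n/2.
\end{equation}
In particular, $K_D$ is neither additive nor convex.
\end{corollary}
\begin{proof}
Take $\rho$ from Theorem \ref{thm:zero}, and put $\sigma=\sigma_n$ and $\sigma'=\rho^{\otimes Cn}$. Then $K_D(\sigma')=Cn\,K_D(\rho)=0$, and Theorem \ref{thm:main} gives the bounds for $\sigma$ and $\sigma\otimes\sigma'$.

Embed the two states in orthogonal subspaces on each side. Alice and Bob can then sort $j$ copies of the mixture without disturbing them. With probability tending to one, they obtain $(1/2-o(1))j$ copies of $\sigma\otimes\sigma'$.
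\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:activation}]
A separable state $\rho$ can be prepared by LOCC. Hence $E_D(\sigma\otimes\rho)\leq E_D(\sigma)\leq K_D(\sigma)$ for every $\sigma$, and $\alpha(\rho)=0$.

Let $\rho$ be entangled. Let $\tilde\sigma_n$ be the state obtained by keeping $\sigma_n$ with probability $1/(Cn)$ and otherwise replacing it by a product state, with a flag telling both parties which case occurred. This is an LOCC operation, so $K_D(\tilde\sigma_n)\leq2^{-n}$. With probability tending to one, $j$ copies of $\tilde\sigma_n\otimes\rho$ contain $(1-o(1))j/(Cn)$ copies of $\sigma_n\otimes\rho^{\otimes Cn}$. Therefore $E_D(\tilde\sigma_n\otimes\rho)\geq1/C$ for every $n$, and $\alpha(\rho)\geq1/C$.
\end{proof}

\subsection{Channels}

\begin{proof}[Proof of Theorem \ref{thm:channels}]
We use teleportation simulation \cite{bdsw,plob}. To a state $\sigma_{AB}$ we associate the following channel $\mathcal T_\sigma$, whose input space is a copy of $A$. It prepares $\sigma$, measures the input and $A$ in the Bell basis, and outputs $B$ together with the classical outcome.

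The environment of $\mathcal T_\sigma$ consists of a purification of $\sigma$ and a copy of the outcome. Each use of the channel in an adaptive protocol can thus be replaced by one copy of $\sigma$ and one public message, without changing what the adversary holds. Hence $P_\leftrightarrow(\mathcal T_\sigma)\leq K_D(\sigma)$.

Conversely, if Alice sends half of a maximally entangled state through $\mathcal T_\sigma$, the parties share $\sigma$ up to a Weyl operator on her side. She removes it after Bob announces the outcome. Hence $Q_\leftrightarrow(\mathcal T_\sigma\otimes\mathcal T_{\sigma'})\geq E_D(\sigma\otimes\sigma')$. Now take $\mathcal L_n=\mathcal T_\sigma$ and $\mathcal N_n=\mathcal T_{\sigma'}$, with the states of Corollary \ref{cor:states}.
\end{proof}

\begin{remark}
For any channel $\mathcal N$ which is not entanglement breaking, we may apply Theorem \ref{thm:main} to its Choi state. The same proof gives channels $\mathcal L_n$ with $P_\leftrightarrow(\mathcal L_n)\leq2^{-n}$ and $Q_\leftrightarrow(\mathcal L_n\otimes\mathcal N^{\otimes Cn})\geq n$. This covers those compositions of two PPT channels which are not entanglement breaking. They exist by \cite{oai}, and their two-way private capacity is zero by \cite{dbh}.
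\end{remark}

\subsection{Comparison with earlier methods}

The step taken from \cite{fn} is Lemma \ref{lem:linear}, and its decisive use is \eqref{eq:mult}. Bob may entangle any number of cells in his measurement, and the multiplicative norm reduces all these choices to the one-cell identity \eqref{eq:flip}. A two-copy bound of the same kind controls the capacity of the channels in \cite{ss}. In our setting the bound does not suffice alone, because Alice's measurement biases the distribution of the labels. Proposition \ref{prop:single} and Lemma \ref{lem:lists} limit this bias. We cannot use the partial transpose between Alice and Bob instead: a multiplicative bound on $E_D$ which is blind to PPT states would also apply to $\sigma_n\otimes\rho^{\otimes Cn}$ for PPT $\rho$.

Several other ingredients have known sources. Hiding the label of a Bell state in a data hiding state \cite{tdl} goes back to \cite{hhho1}, and \cite{cf} bounds distillable entanglement through local indistinguishability. The states in those works keep their key, whereas ours must lose it. The use of an entanglement witness with local Bell measurements in Proposition \ref{prop:read} follows \cite{mas,bus}. Storing information in an unknown basis is the idea of locking \cite{dhlst}, and it was used against LOCC adversaries in \cite{liu}. Fourier analysis of linear secret sharing under leakage appears in \cite{bdir}. What is new here, to our knowledge, is the cell and the estimate of Theorem \ref{thm:fourier}, which turn the small one-copy advantage of an arbitrary entangled state into a gap between asymptotic rates.

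We have shown that $K_D(\sigma_n)$ is exponentially small, not that it vanishes. Whether two states with distillable key exactly zero can have positive key together is not decided by our argument.

\begin{thebibliography}{99}

\bibitem{bdir}
Benhamouda, F., Degwekar, A., Ishai, Y. and Rabin, T.
{\it On the local leakage resilience of linear secret sharing schemes.}
CRYPTO 2018.

\bibitem{bdsw}
Bennett, C.H., DiVincenzo, D.P., Smolin, J.A. and Wootters, W.K.
{\it Mixed-state entanglement and quantum error correction.}
Phys. Rev. A 54, 3824 (1996).

\bibitem{bhptw}
Blakaj, V., Horodecki, K., Poszwa, S., Theurer, T. and Winczewski, M.
{\it NPT states with zero distillable secret key and the relative entropy of secrecy.}
arXiv:2611.37775.

\bibitem{bra}
Brand\~ao, F.G.S.L.
{\it Entanglement activation and the robustness of quantum correlations.}
Phys. Rev. A 76, 030301(R) (2007).

\bibitem{bcy}
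Brand\~ao, F.G.S.L., Christandl, M. and Yard, J.
{\it Faithful squashed entanglement.}
Comm. Math. Phys. 306, 805--830 (2011).

\bibitem{bus}
Buscemi, F.
{\it All entangled quantum states are nonlocal.}
Phys. Rev. Lett. 108, 200401 (2012).

\bibitem{cehhor}
Christandl, M., Ekert, A., Horodecki, M., Horodecki, P., Oppenheim, J. and Renner, R.
{\it Unifying classical and quantum key distillation.}
TCC 2007, arXiv:quant-ph/0608199.

\bibitem{cf}
Christandl, M. and Ferrara, R.
{\it Private states, quantum data hiding, and the swapping of perfect secrecy.}
Phys. Rev. Lett. 119, 220506 (2017).

\bibitem{dbh}
Das, S., B\"auml, S. and Horodecki, K.
{\it The composition of any two PPT channels is key breaking.}
arXiv:2612.02372.

\bibitem{dw}
Devetak, I. and Winter, A.
{\it Distillation of secret key and entanglement from quantum states.}
Proc. R. Soc. A 461, 207--235 (2005).

\bibitem{dhlst}
DiVincenzo, D.P., Horodecki, M., Leung, D.W., Smolin, J.A. and Terhal, B.M.
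{\it Locking classical correlations in quantum states.}
Phys. Rev. Lett. 92, 067902 (2004).

\bibitem{evww}
Eggeling, T., Vollbrecht, K.G.H., Werner, R.F. and Wolf, M.M.
{\it Distillability via protocols respecting the positivity of partial transpose.}
Phys. Rev. Lett. 87, 257902 (2001).

\bibitem{fai}
Faisal, I.
{\it Bound entanglement with negative partial transpose exists in every local dimension at least three.}
arXiv:2611.34921.

\bibitem{fhs}
Fawzi, O., Hayden, P. and Sen, P.
{\it From low-distortion norm embeddings to explicit uncertainty relations and efficient information locking.}
J. ACM 60(6), 44 (2013).

\bibitem{fn}
Fukuda, M. and Nechita, I.
{\it Additivity rates and PPT property for random quantum channels.}
arXiv:1411.6881.

\bibitem{gb}
Gurvits, L. and Barnum, H.
{\it Largest separable balls around the maximally mixed bipartite quantum state.}
Phys. Rev. A 66, 062311 (2002).

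\bibitem{hm}
Harrow, A.W. and Montanaro, A.
{\it Testing product states, quantum Merlin--Arthur games and tensor optimization.}
J. ACM 60(1), 3 (2013).

\bibitem{hlsw}
Hayden, P., Leung, D., Shor, P.W. and Winter, A.
{\it Randomizing quantum states: constructions and applications.}
Comm. Math. Phys. 250, 371--391 (2004).

\bibitem{hhho1}
Horodecki, K., Horodecki, M., Horodecki, P. and Oppenheim, J.
{\it Secure key from bound entanglement.}
Phys. Rev. Lett. 94, 160502 (2005).

\bibitem{hhho2}
Horodecki, K., Horodecki, M., Horodecki, P. and Oppenheim, J.
{\it General paradigm for distilling classical key from quantum states.}
IEEE Trans. Inform. Theory 55, 1898--1929 (2009).

\bibitem{hhh}
Horodecki, P., Horodecki, M. and Horodecki, R.
{\it Bound entanglement can be activated.}
Phys. Rev. Lett. 82, 1056 (1999).

\bibitem{lwzg}
Li, K., Winter, A., Zou, X. and Guo, G.
{\it Private capacity of quantum channels is not additive.}
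Phys. Rev. Lett. 103, 120501 (2009).

\bibitem{liu}
Liu, Y.-K.
{\it Single-shot security for one-time memories in the isolated qubits model.}
CRYPTO 2014.

\bibitem{mas}
Masanes, Ll.
{\it All bipartite entangled states are useful for information processing.}
Phys. Rev. Lett. 96, 150501 (2006).

\bibitem{mww}
Matthews, W., Wehner, S. and Winter, A.
{\it Distinguishability of quantum states under restricted families of measurements with an application to quantum data hiding.}
Comm. Math. Phys. 291, 813--843 (2009).

\bibitem{mon}
Montanaro, A.
{\it Weak multiplicativity for random quantum channels.}
Comm. Math. Phys. 319, 535--555 (2013).

\bibitem{oai}
OpenAI.
{\it Entanglement with zero distillable secret key in local dimension ten.}
Preprint, github.com/openai/math (2026).

\bibitem{ow}
Ozarow, L.H. and Wyner, A.D.
{\it Wire-tap channel II.}
AT\&T Bell Lab. Tech. J. 63, 2135--2157 (1984).

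\bibitem{plob}
Pirandola, S., Laurenza, R., Ottaviani, C. and Banchi, L.
{\it Fundamental limits of repeaterless quantum communications.}
Nat. Commun. 8, 15043 (2017).

\bibitem{sst}
Shor, P.W., Smolin, J.A. and Terhal, B.M.
{\it Nonadditivity of bipartite distillable entanglement follows from a conjecture on bound entangled Werner states.}
Phys. Rev. Lett. 86, 2681 (2001).

\bibitem{ss}
Smith, G. and Smolin, J.A.
{\it Extensive nonadditivity of privacy.}
Phys. Rev. Lett. 103, 120503 (2009).

\bibitem{sy}
Smith, G. and Yard, J.
{\it Quantum communication with zero-capacity channels.}
Science 321, 1812--1815 (2008).

\bibitem{tdl}
Terhal, B.M., DiVincenzo, D.P. and Leung, D.W.
{\it Hiding bits in Bell states.}
Phys. Rev. Lett. 86, 5807 (2001).

\bibitem{tw}
Tyagi, H. and Watanabe, S.
{\it Converses for secret key agreement and secure computing.}
IEEE Trans. Inform. Theory 61, 4809--4827 (2015).

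\bibitem{vw}
Vollbrecht, K.G.H. and Wolf, M.M.
{\it Activating distillation with an infinitesimal amount of bound entanglement.}
Phys. Rev. Lett. 88, 247901 (2002).

\bibitem{wy}
Winter, A. and Yang, D.
{\it Potential capacities of quantum channels.}
IEEE Trans. Inform. Theory 62, 1415--1424 (2016).

\end{thebibliography}
\end{document}
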